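\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\dbs}{\overline{\partial}^*}
\newcommand{\lc}{\lrcorner}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Campana's special manifolds under deformation and specialization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
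We decide both halves of Campana's conjecture that special K\"ahler manifolds are stable under deformation and specialization. The first half is true: in a K\"ahler family the dimension of the core is upper semi-continuous for the analytic Zariski topology. Its proof applies the extension map and the obstruction equation of Rao and Zhao to symmetric differentials. The second half is false: in every dimension $n\geq3$ there is a smooth family of simply connected special projective manifolds whose limit has a core of dimension $n-2$. In these families the Kobayashi pseudometric vanishes identically on every fiber except the central one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines how Campana's class of special manifolds behaves in smooth K\"ahler families. We transport the symmetric differentials of nearby fibers to the central fiber, where they become the solutions of one obstruction equation. From this we deduce that small deformations of a special manifold are special. We then move the center of a blow-up on a ruled surface, and use the resulting family to construct special projective manifolds with a non-special limit. We also compare the entire curves and the Kobayashi pseudometrics of the fibers of this family.

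All manifolds are connected. A \emph{family} $\pi:\mathcal X\to T$ is a proper holomorphic submersion of complex manifolds with connected fibers $X_t$, and $\Delta$ denotes a small disk centered at $0\in\C$. Let $X$ be a compact K\"ahler manifold and $p\geq1$. A saturated invertible subsheaf $L\subset\Omega^p_X$ has Iitaka dimension $\kappa(L)\leq p$, and it is a \emph{Bogomolov sheaf} if equality holds. The manifold $X$ is \emph{special} if it has no Bogomolov sheaf. The \emph{essential dimension} $\ess(X)$ is the largest $p$ for which $\Omega^p_X$ contains a Bogomolov sheaf, and is $0$ if $X$ is special. It is the dimension of the base of Campana's \emph{core}, the canonical fibration of $X$ with special general fibers and orbifold base of general type \cite{C04}.

One of the basic conjectures of this theory is the following.

\begin{conjecture}[Campana, see \cite{C04,C11,C20}]\label{conj}
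The class of special compact K\"ahler manifolds is stable under deformation and under specialization. That is, for a family of compact K\"ahler manifolds over $\Delta$:
\begin{enumerate}
\item\label{c1} if $X_0$ is special, then $X_t$ is special for small $t$;
\item\label{c2} if $X_t$ is special for all $t\neq0$, then $X_0$ is special.
\end{enumerate}
\end{conjecture}

The conjecture holds for curves and surfaces. Indeed, a K\"ahler surface is special exactly when it is not of general type and has virtually abelian fundamental group \cite[Section 3]{C04}. The invariance of plurigenera shows that the condition $\ess(X)=\dim X$ is a deformation invariant. This invariance is due to Siu \cite{Siu} for projective families. It has recently been extended to K\"ahler families by Li--P\u aun--Wang--Zhou \cite{LPWZ}, and to log plurigenera by Hu--Liu \cite{HL}. Campana's abelianity conjecture, a proof of which is announced in \cite{OAI}, gives a topological obstruction to being special. These results do not decide Conjecture \ref{conj}. Simply connected manifolds need not be special, the orbifold bases of the fibers need not form a family, and the dimensions of spaces of symmetric differentials can jump \cite{Br}. To our knowledge, both \eqref{c1} and \eqref{c2} were open in dimension at least three.

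Our proof of \eqref{c1} uses a tool from the work of Rao and Zhao \cite{RZ} on the deformation invariance of Hodge numbers, which builds on Liu--Rao--Yang \cite{LRY}. Let $\varphi=\varphi(t)$ be the Beltrami differential of $X_t$. The operator $e^{i_\varphi}$ maps $(p,0)$-forms on $X_0$ to $(p,0)$-forms on $X_t$, and $e^{i_\varphi}\sigma$ is holomorphic exactly when
\[
\big(\db+[\p,i_\varphi]\big)\sigma=0.
\]
They solve this equation by iterating the Green's operator of $X_0$. For symmetric powers of $\Omega^p$ the equation may be obstructed, but the iteration still parametrizes all of its solutions (Proposition \ref{iteration}). We combine this with a theorem of Hacon--McKernan--Xu \cite{HMX}, which allows us to detect Bogomolov sheaves in one fixed symmetric power. The outcome is a strong form of Conjecture \ref{conj}.\eqref{c1}.

\begin{theorem}[= Theorem \ref{open}]\label{open-intro}
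Let $\pi:\mathcal X\to T$ be a family of compact K\"ahler manifolds. For every $p\geq1$, the set $\{t\in T\mid \ess(X_t)\geq p\}$ is a closed analytic subset of $T$. In particular, the special fibers are parametrized by a Zariski open subset of $T$.
\end{theorem}

The other half of the conjecture fails in every dimension in which it was not known.

\begin{theorem}[= Theorems \ref{limit}+\ref{kob}]\label{limit-intro}
For every $n\geq3$ there is a smooth projective family $\pi:\mathcal X\to\Delta$ of simply connected $n$-dimensional manifolds with the following properties.
\begin{enumerate}
\item For $t\neq0$, the fiber $X_t$ is special. It contains a dense entire curve, and its Kobayashi pseudometric vanishes identically.
\item The fiber $X_0$ is not special, and $\ess(X_0)=n-2$. It contains no Zariski dense entire curve, and its Kobayashi pseudometric does not vanish identically.
\end{enumerate}
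\end{theorem}

Thus being special depends on more than the deformation class or the diffeomorphism type. The Kobayashi pseudometric is upper semi-continuous in families (see \cite{KLV}), and Theorem \ref{limit-intro} shows that its vanishing does not pass to smooth projective limits. The examples agree with Campana's prediction that special manifolds are those with vanishing Kobayashi pseudometric.

The mechanism is visible in one formula. On a suitable ruled surface, the ruling is locally the function $xy^3$, which vanishes to order $4$ along the exceptional curve $G$ over $x=y=0$. For a Beltrami differential built from a cut-off function $\chi$, its extension is
\[
xy^3+3t\chi\,xy^2+3t^2\chi^2\,xy+t^3\chi^3\,x .
\]
Each step lowers the order along $G$ by one, so $G$ becomes a reduced component of its fiber when $t\neq0$. We make the other reduced components of that fiber multiple by passing to an elliptic threefold over the surface.

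Several ingredients have a history. Simply connected non-special elliptic threefolds were found by Bogomolov--Tschinkel \cite{BT}. Fibers with no reduced component and with coprime multiplicities were used by Campana \cite{C05} on surfaces of general type, and by Bartsch--Campana--Javanpeykar--Wittenberg \cite{BCJW} to construct weakly special threefolds which are not special. The new point here is that such a fiber can be removed by a deformation of the total space when the general fiber is special. Our construction of entire curves follows the approach of Buzzard--Lu \cite{BL} to elliptic surfaces.

We leave one value of the essential dimension undecided.

\begin{question}
Can a limit of special K\"ahler manifolds of dimension $n$ have essential dimension $n-1$?
\end{question}

\section{An extension equation for symmetric differentials}\label{sec-ext}

This section adapts the extension equation of \cite{RZ} to symmetric powers of $\Omega^p$, and describes its solutions. No K\"ahler hypothesis is needed here.

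\subsection{Extension maps}
Let $\pi:\mathcal X\to T$ be a family and $0\in T$. By Kuranishi's theorem \cite{Ku}, for $t$ near $0$ the fiber $X_t$ is the smooth manifold $X_0$ with the complex structure given by an integrable Beltrami differential
\[
\varphi=\varphi(t)\in A^{0,1}(X_0,T^{1,0}_{X_0}),\qquad \varphi(0)=0 .
\]
It depends holomorphically on $t$ in a H\"older norm of any prescribed order. Write $i_\varphi=\varphi\lc$ for the contraction, and put
\[
D_t=\db+[\p,i_\varphi]=\db+\p\circ i_\varphi-i_\varphi\circ\p .
\]

\begin{proposition}[{\cite[Propositions 2.3, 2.7, 2.13 and Lemma 2.9]{RZ}}]\label{rz}
For small $t$ the following hold.
\begin{enumerate}
\item One has $e^{-i_\varphi}\circ d\circ e^{i_\varphi}=\p+D_t$. In particular, $D_t^2=0$.
\item A local function $u$ is holomorphic on $X_t$ if and only if $D_tu=\db u-\varphi\lc\p u=0$.
\item The map $e^{i_\varphi}:\Lambda^{p,0}X_0\to\Lambda^{p,0}X_t$ is an isomorphism of smooth bundles. A local $(p,0)$-form $e^{i_\varphi}\sigma$ is holomorphic on $X_t$ if and only if $D_t\sigma=0$.
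\end{enumerate}
\end{proposition}

Since $i_\varphi$ is a derivation of degree zero, we have
\[
D_t(u\sigma)=D_tu\wedge\sigma+uD_t\sigma
\]
for a function $u$ and a $(p,0)$-form $\sigma$. The Leibniz rule therefore extends $D_t$ to an operator
\[
D_t=\db-P(t):A^0(X_0,S^m\Omega^p_{X_0})\longrightarrow A^{0,1}(X_0,S^m\Omega^p_{X_0}).
\]
Here $P(t)$ has order one, and its coefficients are linear in $\varphi$ and its first derivatives.

\begin{lemma}\label{sym}
The map $S^m(e^{i_\varphi})$ identifies $\ker D_t$ with $H^0(X_t,S^m\Omega^p_{X_t})$. These identifications are compatible with the products in the symmetric algebras.
\end{lemma}

\begin{proof}
Pull back a local holomorphic frame of $\Omega^p_{X_t}$ by $e^{i_\varphi}$, and let $\{\theta_a\}$ be the monomials of degree $m$ in the resulting frame. By Proposition \ref{rz}.(3), $D_t\theta_a=0$. Hence $D_t(\sum u_a\theta_a)=\sum D_tu_a\otimes\theta_a$, and Proposition \ref{rz}.(2) gives the first claim. The second is clear.
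\end{proof}

From now on we use this identification without mention.

\subsection{Solutions of the obstruction equation}
Let $V$ be a holomorphic vector bundle on $X_0$. Fix Hermitian metrics, and let $\HH$ and $\G$ be the harmonic projection and the Green's operator of $\db$. Consider operators
\[
D_t=\db-P(t):A^0(V)\longrightarrow A^{0,1}(V),
\]
where $P(t)$ has order one, depends holomorphically on $t$ as above, and satisfies $P(0)=0$. By the Schauder estimates, $\dbs\G P(t)$ has norm $O(|t|)$ on the H\"older space $C^{2,\alpha}$. So the series
\[
\cR_t=\sum_{j=0}^\infty\big(\dbs\G P(t)\big)^j
\]
converges for small $t$, is holomorphic in $t$, and satisfies $\cR_0=\mathrm{id}$.

\begin{proposition}\label{iteration}
For small $t$ the following hold.
\begin{enumerate}
\item The map $h\mapsto\cR_th$ is an isomorphism
\[
\{h\in H^0(X_0,V)\mid D_t\cR_th=0\}\longrightarrow\ker D_t,
\]
and its inverse is $\HH$.
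\item Suppose that $D_t$ extends to an operator $A^{0,1}(V)\to A^{0,2}(V)$ of the same form, with $D_t^2=0$. If $H^1(X_0,V)=0$, then $D_t\cR_th=0$ for every $h\in H^0(X_0,V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $D_t\sigma=0$, the Hodge decomposition gives
\[
\sigma=\HH\sigma+\dbs\G\db\sigma=\HH\sigma+\dbs\G P(t)\sigma,
\]
so $\sigma=\cR_t\HH\sigma$. Also $\HH\cR_th=h$, because $\HH\dbs=0$. This proves (1).

For (2), put $\sigma=\cR_th$ and $\theta=D_t\sigma$. There are no nonzero harmonic $V$-valued $(0,1)$-forms, so
\[
\theta=\db\dbs\G P(t)\sigma-P(t)\sigma=-\dbs\db\G P(t)\sigma .
\]
Thus $\theta$ is $\dbs$-exact. Since $D_t\theta=0$, we obtain $\theta=\dbs\G\db\theta=\dbs\G P(t)\theta$. The operator $\dbs\G P(t)$ has norm less than one on $C^{1,\alpha}$ for small $t$, so $\theta=0$.
\end{proof}

\section{Semi-continuity of the essential dimension}\label{sec-open}

In this section all compact manifolds are K\"ahler, up to modification. We prove Theorem \ref{open-intro}.

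\subsection{Strategy and main result}
We first recall Campana's description of Bogomolov sheaves. A \emph{fibration} is a dominant meromorphic map with connected general fibers. Let $f:X\to Y$ be a holomorphic fibration of manifolds. For a prime divisor $D\subset Y$, let $m_D$ be the \emph{minimum} of the multiplicities of the components of $f^*D$ which dominate $D$, and put
\[
\Delta_f=\sum_D\Big(1-\frac1{m_D}\Big)D .
\]
A fibration onto a base of positive dimension is \emph{of general type} if $K_Y+\Delta_f$ is big on every holomorphic bimeromorphic model of it with smooth source and target.

\begin{theorem}[Bogomolov \cite{Bo}; Campana {\cite[Theorems 2.26, 2.27]{C04}}]\label{BC}
Let $X$ be a compact K\"ahler manifold and $p\geq1$. A line bundle $L$ with a nonzero map $L\to\Omega^p_X$ satisfies $\kappa(L)\leq p$. Bogomolov sheaves $L\subset\Omega^p_X$ correspond bijectively to bimeromorphic classes of fibrations of general type $f:X\dashrightarrow Y$ with $\dim Y=p$. Under this correspondence $L$ is the saturation of $f^*K_Y$, and $f$ is the Iitaka fibration of $L$.
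\end{theorem}

In particular, if $L\to\Omega^p_X$ is nonzero and $\kappa(L)\geq p$, then the saturation of its image is a Bogomolov sheaf.

\begin{theorem}\label{open}
Let $\pi:\mathcal X\to T$ be a family of compact K\"ahler manifolds. For every $p\geq1$,
\[
T_p=\{t\in T\mid \Omega^p_{X_t}\text{ contains a Bogomolov sheaf}\}
\]
is a closed analytic subset of $T$. Hence so is $\{t\mid\ess(X_t)\geq p\}=\bigcup_{q\geq p}T_q$.
\end{theorem}

The proof has three steps. We show that Bogomolov sheaves are detected by symmetric differentials of one fixed degree. We then use the iteration in all degrees to show that $T_p$ is closed. Finally, we use it in the fixed degree to show that $T_p$ is analytic.

\subsection{Detection in a fixed degree}
Call a linear space $V$ of continuous sections of $S^m\Omega^p_X$ \emph{pure} if for each $x\in X$ there is $\omega\in\Omega^p_X|_x$ with $V(x)\subset\C\,\omega^m$. Purity is expressed by homogeneous polynomial equations in the values of a basis of $V$. It is preserved by the maps $S^m(e^{i_\varphi})$.

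\begin{lemma}\label{pure}
Let $V\neq0$ be a pure space of holomorphic sections of $S^m\Omega^p_X$. There is a saturated invertible subsheaf $L\subset\Omega^p_X$ with $V\subset H^0(X,L^m)$. It is determined by any nonzero element of $V$.
\end{lemma}

\begin{proof}
Contraction with a nonzero $s\in V$ is a map $(S^{m-1}\Omega^p_X)^*\to\Omega^p_X$ of generic rank one. Let $L$ be the saturation of its image. It is reflexive of rank one, hence invertible, and it is a subbundle outside a set of codimension at least two. Outside this set the elements of $V$ are sections of $L^m$, and they extend by Hartogs' theorem.
\end{proof}

We need the following case of \cite[Theorem 1.3]{HMX}. For each $p$ there is an integer $m(p)\geq1$ with this property: if $(Y,B)$ is a projective log canonical pair of dimension $p$, the coefficients of $B$ lie in $\{1-1/a\mid a\geq1\text{ an integer}\}$, and $K_Y+B$ is big, then $|\lfloor m(p)(K_Y+B)\rfloor|$ defines a birational map.

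\begin{proposition}\label{uniform}
Let $X$ be a compact K\"ahler manifold and $m=m(p)$. Then $\Omega^p_X$ contains a Bogomolov sheaf if and only if there are sections $s_0,\dots,s_p\in H^0(X,S^m\Omega^p_X)$ which span a pure space, with $s_0\neq0$ and
\begin{equation}\label{rank}
d(s_1/s_0)\wedge\cdots\wedge d(s_p/s_0)\not\equiv0 .
\end{equation}
\end{proposition}

\begin{proof}
If such sections exist, the sheaf $L$ of Lemma \ref{pure} has $\kappa(L)\geq p$.

Conversely, take a fibration of general type on $X$ with $p$-dimensional base. By flattening and resolution \cite[Lemma 1.3]{C04}, it has a smooth holomorphic model $f:X'\to Y$, with a modification $u:X'\to X$, such that
\begin{equation}\label{neat}
\text{every divisor $F\subset X'$ with $\operatorname{codim}f(F)\geq2$ is $u$-exceptional.}
\end{equation}
This says that every prime divisor of $X$ dominates $Y$ or a divisor of $Y$, so it persists under further modifications of $Y$. The base is Moishezon. We may therefore assume that $Y$ is projective and that $\Delta_f$ has simple normal crossing support. Since $K_Y+\Delta_f$ is big, there are sections $\eta_0,\dots,\eta_p$ of $mK_Y+\lfloor m\Delta_f\rfloor$ whose ratios $\eta_i/\eta_0$ are algebraically independent.

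The pull-backs $f^*\eta_i$ are meromorphic sections of $S^m\Omega^p_{X'}$. Let $F$ be a prime divisor which dominates a divisor $D\subset Y$, and let $a\geq m_D$ be its multiplicity in $f^*D$. The pull-back of a local generator of $K_Y$ vanishes to order at least $a-1$ along $F$. Hence $f^*\eta_i$ has order at least
\[
m(a-1)-am\Big(1-\frac1{m_D}\Big)=m\Big(\frac a{m_D}-1\Big)\geq0
\]
along $F$. There are no poles along divisors dominating $Y$. By \eqref{neat}, the $f^*\eta_i$ define sections $s_i$ on $X$ without poles in codimension one, so the $s_i$ are holomorphic. Their span is pure on a dense open set, hence everywhere, and they satisfy \eqref{rank}.
\end{proof}

\subsection{Proof of Theorem \ref{open}}
Fix $p$, put $m=m(p)$, and work near an arbitrary point $0\in T$. By Lemma \ref{sym} and Proposition \ref{iteration}.(1), the symmetric differentials of a given degree on a nearby fiber are the sections $\cR_th$ with $D_t\cR_th=0$.

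\smallskip
\emph{The set $T_p$ is closed.} Let $t_j\to0$ with $t_j\in T_p$. Choose sections $s_{0,j},\dots,s_{p,j}$ on $X_{t_j}$ as in Proposition \ref{uniform}, scaled so that $\HH s_{0,j}$ has norm one. After passing to a subsequence, $\HH s_{0,j}$ converges to a nonzero $h\in H^0(X_0,S^m\Omega^p_{X_0})$. Since $\cR_{t_j}\to\mathrm{id}$, the sections $s_{0,j}$ converge uniformly to $h$.

Fix $k\geq1$. The monomials of degree $k$ in $s_{0,j},\dots,s_{p,j}$ span a pure space $V_j^k$ of sections of $S^{km}\Omega^p_{X_{t_j}}$. By \eqref{rank} it has dimension $\binom{k+p}p$. For large $j$, Proposition \ref{iteration}.(1) in degree $km$ shows that $\HH V_j^k$ has the same dimension. Along a subsequence, the spaces $\HH V^k_j$ converge in the Grassmannian to a subspace
\[
V^k\subset H^0(X_0,S^{km}\Omega^p_{X_0}),\qquad \dim V^k=\binom{k+p}p .
\]
A basis of $V^k$ is a uniform limit of bases of $V_j^k$, so $V^k$ is pure. Moreover $h^k\in V^k$, since $s_{0,j}^k\to h^k$.

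Let $L\subset\Omega^p_{X_0}$ be the subsheaf determined by $h$. By Lemma \ref{pure}, $V^k\subset H^0(X_0,L^{km})$. Thus $h^0(L^{km})\geq\binom{k+p}p$ for every $k$, and $\kappa(L)\geq p$. Hence $0\in T_p$.

\smallskip
\emph{The set $T_p$ is analytic.} Shrink $T$ so that Proposition \ref{iteration} applies in degree $m$. Let $\mathrm{Gr}$ be the Grassmannian of $(p+1)$-dimensional subspaces of $H^0(X_0,S^m\Omega^p_{X_0})$, which may be empty. Put
\[
\mathcal Q=\{(t,V)\in T\times\mathrm{Gr}\mid D_t\cR_tV=0\text{ and }\cR_tV\text{ is pure}\}.
\]
Evaluating these conditions at the points of $X_0$ gives holomorphic equations in $(t,V)$. So $\mathcal Q$ is a closed analytic subset.

For $(t,V)\in\mathcal Q$, let $s_0,\dots,s_p$ be the image under $\cR_t$ of a basis of $V$. Let $s_{i,a}$ be the components of $s_i$ in a local frame of $S^m\Omega^p_{X_0}$. By purity, $s_{i,a}=(s_i/s_0)s_{0,a}$ where $s_0\neq0$, and so
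\[
\sum_{i=0}^p(-1)^is_{i,a}\,ds_{0,a}\wedge\cdots\wedge\widehat{ds_{i,a}}\wedge\cdots\wedge ds_{p,a}
=s_{0,a}^{p+1}\,d(s_1/s_0)\wedge\cdots\wedge d(s_p/s_0).
\]
At each point of $X_0$ the left side is holomorphic in $t$ and in the basis, and a change of basis multiplies it by the determinant. Therefore the locus $\mathcal Q'\subset\mathcal Q$ where \eqref{rank} fails is closed analytic.

Let $\mathrm{pr}:T\times\mathrm{Gr}\to T$ be the projection. By Proposition \ref{uniform}, $T_p=\mathrm{pr}(\mathcal Q\setminus\mathcal Q')$. The closure of $\mathcal Q\setminus\mathcal Q'$ is a union of irreducible components of $\mathcal Q$, and $\mathrm{pr}$ is proper. By Remmert's theorem $\overline{T_p}$ is analytic. Since $T_p$ is closed, the proof is complete. \qed

\section{Non-special limits of special manifolds}\label{sec-limit}

In this section we construct the families of Theorem \ref{limit-intro}. We deform a ruled surface, build elliptic threefolds over it, and finish with a base change. The disk $\Delta$ will be shrunk finitely many times.

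\subsection{Criteria for special manifolds}
The first lemma is a case of \cite[Theorem 2.7]{C04}. We include the short proof.

\begin{lemma}\label{contract}
Let $v:V\to X$ and $q:V\to B$ be surjective morphisms of projective manifolds, and suppose that the general fibers of $q$ are connected and special. If $f:X\dashrightarrow Y$ is a fibration of general type, then $f\circ v$ is constant on the general fiber of $q$.
\end{lemma}

\begin{proof}
Let $L\subset\Omega^p_X$ be the Bogomolov sheaf of $f$. Let $F$ be a general fiber of $q$, and let $r$ be the generic rank of $f\circ v|_F$. The bundle $\Omega^p_V|_F$ has a filtration with quotients $\Lambda^{p-j}N_F^*\otimes\Omega^j_F$, where the conormal bundle $N_F^*$ is trivial. At a general point of $F$, the image of $v^*L$ is spanned by $\alpha_1\wedge\cdots\wedge\alpha_p$, where $\alpha_1,\dots,\alpha_r$ are independent on $F$ and the other $\alpha_i$ are conormal. This gives a nonzero map $v^*L|_F\to\Omega^r_F$. Since $f$ is the Iitaka fibration of $L$, we have $\kappa(v^*L|_F)\geq r$. As $F$ is special, $r=0$.
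\end{proof}

\begin{lemma}\label{curve}
Let $q:X\to\PP^1$ be a holomorphic fibration of a projective manifold. If its general fiber is special and every fiber has a component of multiplicity one, then $X$ is special.
\end{lemma}

\begin{proof}
By Lemma \ref{contract}, a fibration of general type on $X$ factors through $q$, so it is equivalent to $q$. But $\Delta_q=0$ and $K_{\PP^1}$ is not big.
\end{proof}

We also use Nori's lemma \cite[Lemma 1.5]{No}. If $q:X\to B$ is a holomorphic fibration of projective manifolds with general fiber $F$, and every fiber contains a point at which $q$ is submersive, then
\begin{equation}\label{nori}
\pi_1(F)\longrightarrow\pi_1(X)\longrightarrow\pi_1(B)\longrightarrow1
\end{equation}
is exact.

\subsection{Extension of a ruling and of branch curves}
Let $(z,y)$ be affine coordinates on $\PP^1\times\PP^1$. Blow up the origin, and call the exceptional curve $E_2$. Write $E_1$ for the strict transform of $\{z=0\}$ at every stage. Blow up $E_1\cap E_2$, obtaining a curve $M_2$. Then blow up $E_1\cap M_2$, obtaining a curve $M_3$. Call the resulting surface $S'$. It contains a chart $U\cong\C^2$, disjoint from $E_2$, with coordinates $(x,y)$ such that
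\[
z=xy^3,\qquad E_1\cap U=\{x=0\},\qquad M_3\cap U=\{y=0\}.
\]

Let $S_t$ be the blow-up of $S'$ at the point $(x,y)=(0,t)$, with exceptional curve $G$. These surfaces form a smooth projective family $\mathcal S\to\Delta$. The surface $S_0$ is toric. Its fiber over $z=0$ is the following chain.
\begin{equation}\label{chain}
\begin{array}{l|ccccc}
 & E_1&G&M_3&M_2&E_2\\ \hline
\text{self-intersection}&-4&-1&-2&-2&-2\\
\text{multiplicity}&1&4&3&2&1
\end{array}
\end{equation}
Put $E=E_1+E_2$. This is a smooth divisor on each $S_t$.

Choose a real function $\chi\in C_c^\infty(U)$ equal to $1$ near the origin. For small $t$, the map $(x,y)\mapsto(x,y+t\chi)$ extends by the identity to a diffeomorphism of $S'$. It is a translation near the origin, so it lifts to a diffeomorphism $S_0\to S_t$, which preserves $E_1$, $E_2$ and $G$. In the resulting trivialization $\mathcal S\cong S_0\times\Delta$, the Beltrami differential of $S_t$ is
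\begin{equation}\label{beltrami}
\varphi(t)=\frac{t\,\db\chi}{1+t\,\p\chi/\p y}\otimes\frac\p{\p y}.
\end{equation}
Indeed, $x$ and $y+t\chi$ solve $\db u=\varphi\lc\p u$. The support of $\varphi$ lies in a fixed compact subset $K$ of $U^*=U\setminus\{0\}$. A $C^1$ function on an open subset of $S_0\times\Delta$ is holomorphic on $\mathcal S$ exactly when it is holomorphic in $t$ and annihilated by $D_t$.

\begin{lemma}\label{ruling}
The ruling $z_t:S_t\to\PP^1$ has smooth fibers over $\PP^1\setminus\{0\}$. For $t\neq0$, the curve $G$ has multiplicity one in the fiber over $0$.
\end{lemma}

\begin{proof}
All centers of the blow-ups lie over $z=0$, which gives the first claim. Over $U$, the ruling is the following solution of $D_tz_t=0$:
\[
z_t=x(y+t\chi)^3=xy^3+3t\chi\,xy^2+3t^2\chi^2\,xy+t^3\chi^3\,x .
\]
Near $G$ we have $\chi=1$ and $\varphi=0$. There the four coefficients are holomorphic, and vanish along $G$ to orders $4,3,2,1$.
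\end{proof}

Next we produce branch curves which avoid $E$. This is possible because $E_1^2$ and $E_2^2$ are even.

\begin{lemma}\label{branch}
There are a line bundle $\mathcal H$ on $\mathcal S$ and divisors $\mathcal C_1,\mathcal C_2$ with
\[
\cO(\mathcal C_i+E\times\Delta)\cong\mathcal H^2,
\]
such that for every $t\in\Delta$ the curves $C_i=\mathcal C_i\cap S_t$ are smooth, irreducible, disjoint from $E$, transverse to each other, and not contained in a fiber of $z_t$.
\end{lemma}

\begin{proof}
Let $H'$ be an ample divisor on $S_0$, and put
\[
Q=4H'+(H'\cdot E_1)E_1+2(H'\cdot E_2)E_2 .
\]
By \eqref{chain}, $Q\cdot E_1=Q\cdot E_2=0$. The divisor $Q$ is positive on every other irreducible curve, and $Q^2>0$. For a large integer $l$ put
\[
H=lQ-2G-M_2,\qquad N=2H-E .
\]
Then $N\cdot E_1=-4+4=0$ and $N\cdot E_2=-2+2=0$. Also $N^2>0$, and $N$ is positive on the finitely many other torus-invariant curves, among them the fiber $z=\infty$. So $N$ is nef. On a smooth projective toric surface this implies that $N$ is globally generated and that $H^1(S_0,N)=0$ \cite[Sections 3.4, 3.5]{Fu}. By Bertini's theorem, two general sections $c_1,c_2$ of $N$ define curves with the required properties on $S_0$.

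Every line bundle on $S_0$ is trivial on $U^*$, since it is the tensor product of a pull-back from $S'$ and a power of $\cO(G)$. Fix trivializations of $H$ and $\cO(E)$ on $U^*$, the second one so that the canonical section $e$ of $\cO(E)$ equals $x$. Choose all other trivializing open sets disjoint from $K$. On the overlaps $\varphi=0$, so the same transition functions define holomorphic line bundles on $\mathcal S$. Let $\mathcal H$ be the one obtained from $H$. The section $e$ remains holomorphic because $D_tx=0$, and it defines $E\times\Delta$.

On $N$-valued $(0,q)$-forms, define $D_t$ by the chosen trivialization over $U^*$, and by $\db$ outside $K$. Then $D_t^2=0$ by Proposition \ref{rz}. By Proposition \ref{iteration}.(2), the sections $\cR_tc_i$ solve the obstruction equation. They are holomorphic in $t$, so they are holomorphic sections of $\mathcal H^2\otimes\cO(-E\times\Delta)$ on $\mathcal S$. Let $\mathcal C_i$ be their zero divisors. Smoothness, connectedness, transversality and disjointness from $E$ persist for small $t$. So does the positive intersection number with the fibers of $z_t$.
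\end{proof}

\subsection{Elliptic threefolds over the ruled surfaces}
Write $c_1,c_2,e$ for equations of $\mathcal C_1,\mathcal C_2,E\times\Delta$. Let $\wt{\mathcal S}$ be the normalization of the cover
\[
u_1^2=c_1e,\qquad u_2^2=c_2e
\]
of $\mathcal S$, taken in the total space of $\mathcal H\oplus\mathcal H$. Its Galois group is $\Gamma=\{1,\iota_1,\iota_2,\tau\}$, where $\iota_i$ changes the sign of $u_i$ and $\tau=\iota_1\iota_2$.

Away from $E$ the cover is already smooth over $\Delta$. Near a point of $E$ the $c_i$ are units, and the normalization consists of two disjoint copies of $u_1^2=c_1e$, each with stabilizer $\langle\tau\rangle$. Thus $\wt{\mathcal S}\to\Delta$ is smooth. The cover $\wt S_t\to S_t$ is ramified to order two over $C_1$, $C_2$ and $E$, and is \'etale elsewhere. Since $C_1\cup C_2$ misses $E$, the fixed locus of $\iota_i$ on $\wt S_t$ is exactly the smooth curve $\wt C_i=\{u_i=0,\ e\neq0\}$ over $C_i$.

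Let $A$ be an elliptic curve and $\epsilon\in A$ a point of order two. Let $\Gamma$ act on $A$ by
\[
\iota_1(w)=-w,\qquad \iota_2(w)=\epsilon-w,\qquad \tau(w)=w+\epsilon .
\]
For the diagonal action on $\wt S_t\times A$, the element $\tau$ has no fixed points. The fixed loci of $\iota_1$ and $\iota_2$ are the disjoint smooth curves $\wt C_i\times\mathrm{Fix}(\iota_i)$. Blow up these curves to obtain $\widehat W_t$, and put
\[
W_t=\widehat W_t/\Gamma .
\]
The nontrivial stabilizers on $\widehat W_t$ have order two and act as reflections in the exceptional divisors. All these operations can be performed relative to $\Delta$. So the $W_t$ form a smooth projective family $\mathcal W\to\Delta$. Let $f_t$ be the composition $W_t\to S_t\to\PP^1$.

\begin{proposition}\label{threefold}
The maps $f_t:W_t\to\PP^1$ have the following properties.
\begin{enumerate}
\item For every $t$, the general fiber of $f_t$ is a simply connected special surface.
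\item Every component of $f_0^{-1}(0)$ has multiplicity at least two.
\item For $t\neq0$, every fiber of $f_t$ has a component of multiplicity one.
\end{enumerate}
\end{proposition}

\begin{proof}
A general fiber $F\cong\PP^1$ of $z_t$ misses $E$ and $C_1\cap C_2$, and meets both $C_i$ transversally. The corresponding fiber $W_F$ of $f_t$ maps to $F$. Over $F\setminus(C_1\cup C_2)$ it is a bundle with fiber $A$. Near a point of $F\cap C_i$ it is the minimal resolution of $(\text{disk}\times A)/\langle\iota_i\rangle$. The fiber over such a point is of type $I_0^*$, a tree of rational curves with four components of multiplicity one.

Elliptic curves are special, so $W_F$ is special by Lemma \ref{curve}. By \eqref{nori}, $\pi_1(W_F)$ is generated by the image of $\pi_1(A)$. This image is trivial, because a smooth fiber can be taken inside a neighborhood which retracts onto a fiber of type $I_0^*$. This proves (1).

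The curves $C_i$ are not contained in fibers of $z_t$. So each exceptional divisor of $\widehat W_t\to\wt S_t\times A$ dominates $\PP^1$. Outside these divisors, $\widehat W_t\to W_t$ is \'etale. Consequently the multiplicities occurring in a fiber of $f_t$ are exactly those occurring in the corresponding fiber of $\wt S_t\to\PP^1$. These are the multiplicities for $z_t$, except that those of $E_1$ and $E_2$ are doubled.

For $t=0$, the table \eqref{chain} gives the multiplicities $2,4,3,2,2$ over $0$. This proves (2). For $t\neq0$, Lemma \ref{ruling} shows that the components over $G$ have multiplicity one, and that the fibers over $\PP^1\setminus\{0\}$ are generically reduced. This proves (3).
\end{proof}

\subsection{The limit is not special}
Fix $n\geq3$ and put $k=n-2$. Let $Z\subset\PP^k\times\PP^1$ be a general hypersurface of bidegree $(k+2,1)$. It is the blow-up of $\PP^k$ along the base locus of a pencil, which is empty if $k=1$. By adjunction, $K_Z=\cO(1,-1)$. Let $b:Z\to\PP^1$ be the second projection.

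Choose a map $\psi:\PP^1\to\PP^1$ of degree five and put $g=\psi\circ b$. After composing $\psi$ with a general automorphism of its target, no critical value of $g$ is a critical value of $f_0$. By properness the same holds for $f_t$ when $t$ is small. Define
\[
\mathcal X=\mathcal W\times_{\PP^1}Z,\qquad X_t=W_t\times_{\PP^1}Z,
\]
and let $q_t:X_t\to Z$ be the projection. At each point of $X_t$, at least one of $f_t$ and $g$ is submersive. So $\mathcal X\to\Delta$ is a smooth projective family of $n$-dimensional manifolds. The fibers of $q_t$ are fibers of $f_t$.

\begin{theorem}\label{limit}
All the manifolds $X_t$ are simply connected. They are special for $t\neq0$, and $\ess(X_0)=n-2$.
\end{theorem}

\begin{proof}
Let $t\neq0$. By Proposition \ref{threefold}.(3), every fiber of $q_t$ contains a point where $q_t$ is submersive. The general fiber is simply connected, and so is the rational manifold $Z$. By \eqref{nori}, $X_t$ is simply connected. So is $X_0$, which is diffeomorphic to it.

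We show that $X_t$ is special. Let $\ell\subset\PP^k$ be a general line. It misses the base locus of the pencil, so we may regard it as a curve in $Z$. Its preimage $X_\ell\subset X_t$ is smooth by Bertini's theorem, and $X_\ell\to\ell$ is a base change of $f_t$ by a nonconstant map. By Proposition \ref{threefold} and Lemma \ref{curve}, $X_\ell$ is special.

Let $V$ be the variety of pairs $(x,\ell)$, where $x\in X_t$ and $\ell$ is a line through the image of $x$ in $\PP^k$. It is a $\PP^{k-1}$-bundle over $X_t$, and its general fibers over the Grassmannian of lines are the $X_\ell$. By Lemma \ref{contract}, a fibration of general type on $X_t$ would be constant on the general $X_\ell$. Two general points of $X_t$ lie on such a threefold, so the fibration would be constant, which is absurd. Hence $X_t$ is special.

Now let $t=0$. Since $0$ is a critical value of $f_0$, it is a regular value of $g$. Thus $Z_0=g^{-1}(0)$ is a smooth divisor in $|\cO(0,5)|$, and $X_0\to W_0$ is submersive near $q_0^{-1}(Z_0)$. By Proposition \ref{threefold}.(2),
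\begin{equation}\label{multiple}
q_0^*Z_0=\sum_j a_jF_j,\qquad a_j\geq2\ \text{ for all }j .
\end{equation}
The natural map $q_0^*K_Z\to\Omega^k_{X_0}$ vanishes to order at least $a_j-1$ along $F_j$. So it extends to a nonzero map
\[
L=q_0^*K_Z+\sum_j(a_j-1)F_j\longrightarrow\Omega^k_{X_0}.
\]
Since $2(a_j-1)\geq a_j$, the line bundle $2L$ is the sum of $q_0^*(2K_Z+Z_0)$ and an effective divisor. But $2K_Z+Z_0=\cO(2,3)$ is ample. Hence $\kappa(L)\geq k$, and $\ess(X_0)\geq k$.

The general fibers of $q_0$ are special by Proposition \ref{threefold}.(1). By Lemma \ref{contract}, every fibration of general type on $X_0$ factors through $q_0$. Therefore $\ess(X_0)=k=n-2$.
\end{proof}

\subsection{Entire curves and the Kobayashi pseudometric}
We use two standard facts: a holomorphic affine line bundle over $\C$ is trivial, and an entire function can take prescribed values on a closed discrete set. Put $\Sigma=C_1\cap C_2\subset S_t$. This is a finite set.

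\begin{lemma}\label{lift}
Let $\gamma:\C\to S_t\setminus(E\cup\Sigma)$ be holomorphic, with $\gamma(j)\notin C_1\cup C_2$ for all $j\in\mathbb N$. Given points $w_j\in W_t$ over $\gamma(j)$, there is a holomorphic lift $\C\to W_t$ of $\gamma$ which maps each $j$ to $w_j$.
\end{lemma}

\begin{proof}
The set $R=\gamma^{-1}(C_1\cup C_2)$ is closed and discrete. Over $\C\setminus R$, the pull-back of $W_t$ is a flat bundle with fiber $A$ and monodromy in $\Gamma$. The group $\pi_1(\C\setminus R)$ is free on loops around the points $r\in R$. Since $\gamma$ avoids $\Sigma$, the monodromy of each such loop is $1$, $\iota_1$ or $\iota_2$.

Lift this monodromy to the universal cover $\C$ of $A$, as the identity in the first case and as an involution $w\mapsto2\beta_r-w$ in the other two. This defines a flat affine line bundle over $\C\setminus R$ which covers $\gamma^*W_t$. Extend it across each $r$, using the fiber coordinate $w$ in the first case, and the single-valued coordinate
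\[
(w-\beta_r)/\sqrt{\zeta-r}
\]
otherwise, where $\zeta$ is the coordinate of the source. The extended affine bundle has a holomorphic section whose value at each $j$ lies over $w_j$.

This section gives a lift $\C\setminus R\to W_t$ of $\gamma$. Substitute $\zeta-r=\xi^2$ near a point $r\in R$. Then $\gamma$ lifts to $\wt S_t$, and the $A$-coordinate of the section is holomorphic at $\xi=0$. So the lift extends holomorphically across $r$ as a map to $(\wt S_t\times A)/\Gamma$. The map $W_t\to(\wt S_t\times A)/\Gamma$ is a proper modification which is an isomorphism over $S_t\setminus(C_1\cup C_2)$. Hence the lift extends as a map to $W_t$.
\end{proof}

\begin{theorem}\label{kob}
For $t\neq0$, the manifold $X_t$ contains a dense entire curve, and its Kobayashi pseudometric $d_{X_t}$ vanishes identically. On $X_0$, the pseudometric separates points with different images under $b\circ q_0:X_0\to\PP^1$, and every entire curve lies in a fiber of this map.
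\end{theorem}

\begin{proof}
Let $t\neq0$. In the coordinates $(z,y)$ of $\PP^1\times\PP^1$, the curve $G\subset S_t$ lies over $(0,t)$. Consider the open set $\{z\neq0,\ y\neq\infty\}$ of $S_t$, and the chart $(z,v)\in\C^2$ of $S_t$ given by $y=t+zv$. Their union $U_t$ is an affine line bundle over $\PP^1$, whose fiber over $0$ is $G\setminus E_1$. It is disjoint from $E$.

Let $X_t^\circ\subset X_t$ be the dense Zariski open set of points satisfying two conditions:
\begin{itemize}
\item the image in $\PP^k$ lies in a fixed affine chart $\C^k$, outside the base locus of the pencil;
\item the image in $S_t$ lies in $U_t\setminus(C_1\cup C_2)$, outside the fibers of $z_t$ through $\Sigma$.
\end{itemize}
We claim that every sequence $(x_j)_{j\in\mathbb N}$ in $X_t^\circ$ lies on an entire curve.

Choose an entire map to $\C^k$ which interpolates the images of the $x_j$. It lifts to $\alpha:\C\to Z$ with $\alpha(j)=q_t(x_j)$. The set $(g\circ\alpha)^{-1}(z_t(\Sigma))$ is disjoint from $\mathbb N$, so it is closed and discrete. Prescribe on this set and on $\mathbb N$ the values of a section of the affine bundle $(g\circ\alpha)^*U_t$. We obtain a map $\gamma:\C\to U_t\setminus\Sigma$ over $g\circ\alpha$ which interpolates the images of the $x_j$ in $S_t$. By Lemma \ref{lift}, $\gamma$ lifts to $W_t$ through the images of the $x_j$. Together with $\alpha$, this lift is the required entire curve in $X_t$.

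A dense sequence now gives a dense entire curve. The pseudometric $d_{X_t}$ vanishes along this curve and is continuous, so it vanishes identically.

For $X_0$ we use the orbifold Schwarz lemma, as in \cite{CW}. The set $\psi^{-1}(0)$ has five points. The sphere with five orbifold points of order two is hyperbolic. So it carries a metric $\lambda$ of curvature $-1$ with cone angle $\pi$ at these points.

Let $h$ be a holomorphic disk in $X_0$ for which $\mu=b\circ q_0\circ h$ is nonconstant. By \eqref{multiple}, $\mu$ takes each of the five values only with multiplicities $a\geq2$. At a point with $a=2$ the metric $\mu^*\lambda$ is smooth, and at a point with $a>2$ its density tends to zero. Thus $\mu^*\lambda$ is continuous, and it is smooth of curvature $-1$ where it is positive. By Ahlfors' lemma it is bounded by the Poincar\'e metric of curvature $-1$. With this normalization of $d_{X_0}$, it follows that
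\[
d_{X_0}(x,x')\geq\operatorname{dist}_\lambda\big(b(q_0(x)),\,b(q_0(x'))\big)
\]
for all $x,x'\in X_0$. This proves the first assertion about $X_0$. The second follows because $d_{X_0}$ vanishes along entire curves.
\end{proof}

\end{document}
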